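# Fukaya categories of arbitrary real hyperplane arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lauda, Licata and Manion conjectured that a hypertoric convolution algebra describes the partially wrapped Fukaya category of the complexified complement of a simple real hyperplane arrangement. They proved this for cyclic arrangements, and Lee, Li, Liu and Mak proved it for all simple arrangements. We remove the simplicity hypothesis. The Fukaya $A_\infty$-algebra of the chambers is given, over $\mathbb Z$, by magnitude cochains of the chamber graph. It reduces to the convolution algebra for simple arrangements and is not formal in general. We also compute the fully wrapped Fukaya category and show that it depends only on the affine oriented matroid.

## 1. Results

Let $\mathcal A=\{H_1,\dots,H_n\}$ be a set of affine hyperplanes in $\mathbb R^d$, and let $M\subset\mathbb C^d$ be the complement of their complexifications. A *flat* is a nonempty intersection of hyperplanes, and a *vertex* is a flat of dimension zero. We assume that there is a vertex, since otherwise $M$ splits off a factor $\mathbb C$. We also assume $d\ge2$, since arrangements in a line are cyclic. The arrangement is *simple* if any $k$ hyperplanes that meet do so in codimension $k$.

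Let $T$ be the set of chambers. Each $\alpha\in T$ is a Lagrangian $L_\alpha\subset M$. A *polarization* is a linear function $\xi$ that is nonconstant on every flat of positive dimension. Let $P\subset T$ consist of the chambers on which $\xi$ is bounded above. Write $\mathcal W(M)$ for the wrapped Fukaya category and $\mathcal W(M,\xi)$ for the category stopped at the fibre of $\xi$ over $+\infty$ (see §3).

**Previous results.** Let $\widetilde B(\mathcal A,\xi)$ be the convolution algebra of [BLPW, BLPPW]. Lauda–Licata–Manion [LLM] conjectured that, for simple $\mathcal A$, it is the endomorphism algebra of the generator $\bigoplus_{\alpha\in P}L_\alpha$. They proved this for cyclic arrangements, using computations for symmetric products such as [Au, LP]. The strongest result I know is that of Lee–Li–Liu–Mak [LLLM], who proved the conjecture over $\mathbb Z$ for every simple arrangement. Simplicity excludes, for example, the braid arrangements of rank at least two and the arrangements with complement $M_{0,k}$, $k\ge5$.

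**The dg category.** Let $\operatorname{sep}(\alpha,\beta)\in\{0,1\}^n$ record the hyperplanes separating $\alpha$ from $\beta$. Say that $\beta$ is *between* $\alpha$ and $\gamma$ if
$$\operatorname{sep}(\alpha,\beta)+\operatorname{sep}(\beta,\gamma)=\operatorname{sep}(\alpha,\gamma).$$
Let $\mathcal B$ be the dg category over $\mathbb Z$ with object set $T$, freely generated by arrows $\mathsf x_{\alpha\beta}:\alpha\to\beta$ for $\alpha\ne\beta$. The arrow $\mathsf x_{\alpha\beta}$ has degree $1$ and *weight* $\operatorname{sep}(\alpha,\beta)$. Composing from left to right, the differential is
$$d\mathsf x_{\alpha\gamma}=-\sum_{\beta\text{ strictly between }\alpha,\gamma}\mathsf x_{\alpha\beta}\mathsf x_{\beta\gamma}.$$
This is Hepworth's magnitude cochain algebra [H] of the chamber adjacency graph. Let $\mathcal B_P$ be the full subcategory on $P$.

**Theorem A.** *For every $\mathcal A$, simple or not, and every polarization $\xi$, the Lagrangians $L_\alpha$ with $\alpha\in P$ generate $\mathcal W(M,\xi)$. Their full $A_\infty$-subcategory is quasi-isomorphic to $\mathcal B_P$ over $\mathbb Z$, compatibly with degrees and weights.*

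Let $\mathcal P\subset\operatorname{Perf}\mathcal B$ be the thick subcategory generated by $P$. Put $\mathcal P^\perp=\{X:\operatorname{Hom}^*(\mathcal P,X)=0\}$, and define ${}^\perp\mathcal P$ dually.

**Theorem B.** *Up to idempotent completion,*
$$\operatorname{Perf}\mathcal W(M)\simeq\operatorname{Perf}\mathcal B\,/\,\langle\mathcal P^\perp,{}^\perp\mathcal P\rangle .$$
*In particular, $\operatorname{Perf}\mathcal W(M)$ depends only on the affine oriented matroid of $\mathcal A$.*

**Proposition C.** *If $\mathcal A$ is simple, then $\mathcal B_P\simeq\widetilde B(\mathcal A,\xi)$. In general $\mathcal B_P$ is not formal.*

Thus Theorem A contains the conjecture, and the formality it predicts fails without simplicity. We do not use the theorems of [LLM] or [LLLM]. Theorem A also identifies the wrapped Floer groups of the chambers with magnitude cohomology groups, which were computed combinatorially by Koizumi [K].

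The proof uses Koszul duality between cores and cocores, an idea taken from Ekholm–Lekili [EL]. The chambers are cocores, as in the Morse theory of master functions [V, Y]. Their duals are bent imaginary planes, whose Floer algebra we compute directly. The expression of magnitude cohomology as an Ext algebra is due to Asao–Ivanov [AI].

## 2. Tools

We use the partially wrapped categories of [GPS1, GPS2], over $\mathbb Z$. A *stop* $\mathfrak f$ is any closed subset of the contact boundary $\partial_\infty$. The *relative core* consists of the points whose forward Liouville trajectory is bounded or ends in $\mathfrak f$. We use two standard facts.

**(W1)** Suppose the Reeb flow of a contact form on $\partial_\infty\setminus\mathfrak f$ is defined on $\partial_\infty L$ for all positive time. Then it is a cofinal wrapping, so $HW_{\mathfrak f}(L,K)=\varinjlim HF(L^t,K)$. One may instead wrap $K$ backwards. See [GPS1, Lemma 3.29] and [GPS2, §2].

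**(W2)** Shrinking a stop induces a functor. A Liouville hypersurface and its core define the same category, which is invariant under deformations of the Liouville pair [GPS2, §1.1 and Corollary 3.9]. Removing a Weinstein hypersurface from the stop is the quotient by its linking discs [GPS2, Theorem 1.20].

Degrees are defined using $dz_1\wedge\dots\wedge dz_d$. To define weights, let $\ell_i$ be an equation of $H_i$. Equip each Lagrangian $L$ with a branch $\operatorname{Arg}_L:L\to\mathbb R^n$ of $(\arg\ell_i \bmod\pi)_i$, taking the zero branch on chambers. A generator of $CF(L,K)$ has weight $\nu=(\operatorname{Arg}_K-\operatorname{Arg}_L)/\pi\in\mathbb Z^n$ and *total weight* $\sum\nu_i$. Floer operations preserve weights. A Reeb chord $c$ between chambers has $\nu_i=-\frac1\pi\int_c d\arg\ell_i$.

After a small perturbation, the cone of a continuation map is generated by the chords crossed. This gives:

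**(W3)** The map $HF(L^t,K)\to HF(L^{t'},K)$ is an isomorphism in weight $\nu$ if no chord of weight $\nu$ has length in $[t,t']$.

The next lemma is the argument of [GPS2, Theorems 1.13 and 1.14] applied to one object.

**Lemma 1.** *Let $o_1,\dots,o_k$ be hyperbolic zeros of the Liouville field whose unstable manifolds $L_j$ are properly embedded Lagrangians avoiding the stop. If an object $K$ meets the relative core $\mathfrak c$ only in the stable manifolds $W^s(o_j)$, then the $L_j$ generate $K$.*

*Proof.* A point near $o_j$ and off its local stable manifold follows $L_j$ and escapes away from the stop. So $W^s(o_j)$ is a connected Lagrangian submanifold that is open in $\mathfrak c$. Make $K$ transverse to these submanifolds.

The stabilization $K\mapsto K\tilde\times i\mathbb R$ into the product with $(\mathbb C,\{\pm\infty\})$ is fully faithful [GPS2, Theorem 1.5]. Moving one end of $i\mathbb R$ through $+\infty$ produces a zero object, and crosses the product stop once for each point of $K\cap\mathfrak c$. By the wrapping exact triangle [GPS2, Theorem 1.10], $K\tilde\times i\mathbb R$ is an iterated cone of the corresponding linking discs. The same argument applied to $L_j$ identifies every linking disc of $W^s(o_j)\times\{+\infty\}$ with a shift of $L_j\tilde\times i\mathbb R$. ∎

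**Lemma 2.** *Let $L_\alpha,S_\alpha$, for $\alpha\in T$, be objects of a weight-graded $A_\infty$-category over $\mathbb Z$. Put $A=\operatorname{End}(\bigoplus L_\alpha)$ and $\Bbbk=\bigoplus\mathbb Z\,\mathrm{id}_{L_\alpha}$. Assume:*

1. *$H^*A$ is finitely generated in each total weight, and its part of total weight $\le0$ is $\Bbbk$.*
2. *Each $S_\alpha$ is generated by the $L_\beta$, and $H^*\operatorname{Hom}(S_\alpha,L_\beta)=\delta_{\alpha\beta}\mathbb Z$, in degree and weight zero.*
3. *$H^*\operatorname{Hom}(S_\alpha,S_\beta)=\mathbb Z\mathsf y_{\alpha\beta}$, in degree $0$ and weight $-\operatorname{sep}(\alpha,\beta)$, and $\mathsf y_{\alpha\beta}\mathsf y_{\beta\gamma}=\mathsf y_{\alpha\gamma}$ whenever $\beta$ is between $\alpha$ and $\gamma$.*

*Then the full subcategory on the $L_\alpha$ is quasi-isomorphic to $\mathcal B$.*

*Proof.* All other products of the $\mathsf y$'s vanish by weight. By (1), we may replace $A$ by a $\mathbb Z$-free dg algebra $\Bbbk\oplus A_{>0}$, where $A_{>0}$ has positive total weight. By (2) and truncation in weight, the module $\operatorname{Hom}(\bigoplus S_\alpha,\bigoplus L_\beta)$ is quasi-isomorphic to $\Bbbk$. Since the $L_\beta$ generate the $S_\alpha$, the Yoneda lemma identifies $\operatorname{End}(\bigoplus S_\alpha)^{\rm op}$ with $\operatorname{RHom}_A(\Bbbk,\Bbbk)$, the dual of the bar coalgebra $C$ of $A$.

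By (1), $H^*C$ is finitely generated in each total weight. By (3) and universal coefficients, it is free and concentrated in degree zero. It has a basis $[\alpha\gamma]$ with coproduct $\sum[\alpha\beta]\otimes[\beta\gamma]$, summed over $\beta$ between $\alpha$ and $\gamma$. The maps
$$C\longrightarrow C/(C^{<0}+dC^{-1})\longleftarrow H^0C$$
are quasi-isomorphisms of $\mathbb Z$-flat, weight-connected dg coalgebras. The cobar construction preserves such quasi-isomorphisms. Hence $A\simeq\operatorname{Cobar}C\simeq\operatorname{Cobar}H^0C=\mathcal B$. ∎

## 3. Liouville structures

Use real affine coordinates, complexified to $z=x+iy=(w,z')$. Here $w=x_1+iy_1$ is $\xi$ plus a constant, chosen so that every vertex has $x_1\le-10$. The coordinates $z'$ will be specified in §4. Write
$$H_i=\{a_i\cdot x'+b_ix_1+c_i=0\},\qquad\langle v\rangle=(1+|v|^2)^{1/2}.$$
The letters $C$ and $\delta$ denote positive constants that may change from line to line.

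**Lemma 3.** *Put $l_i=a_i\cdot z'+b_iw+c_i$ and $g=\sum\log|l_i|$. Then $\sum|l_i|^{-1}\le C(1+|dg|)$ on $M$. Outside the sets $\{|w-v_1|\le1,\ |z'-v'|\le1\}$ around the vertices $v$, one may replace $dg$ by its $z'$-component.*

*Proof.* Suppose $|l_i(z)|\le t$ for all $i\in I$, with $t$ small. Then these hyperplanes have a common complex point $z_I$ with $|z-z_I|\le Ct$. Away from the vertices their intersection has positive dimension. In that case $w$ is nonconstant on it, and we can choose $z_I$ with the same $w$-coordinate as $z$.

Fix a large $R$. We may assume $t_1=\min|l_i(z)|$ is small. For some $t=t_1R^j$ with $0\le j<n$, no $|l_i(z)|$ lies in $(t,Rt]$. For $I=\{i:|l_i(z)|\le t\}$ we get
$$dg(z-z_I)\ge|I|-C/R\ge\tfrac12 .$$
Since $|z-z_I|\le CR^nt_1$, both claims follow. ∎

### A family of models

In the $w$-plane put
$$E=\{x_1\le-0.9\langle w\rangle\},\qquad\Omega^\pm=\{\pm y_1\ge\tfrac34\langle w\rangle\}.$$
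Choose smooth functions $\rho_0,\rho_1:\mathbb C\to[0,1]$ as follows.

- $\rho_0$ is a function of $x_1/\langle w\rangle$. It is $1$ on $E$ and $0$ where $x_1\ge-0.8\langle w\rangle$.
- $\rho_1$ is an even function of $y_1/\langle w\rangle$. It is $1$ where $|y_1|\le\frac12\langle w\rangle$ and $0$ on $\Omega^\pm$.

Both equal $1$ on $E$ and $0$ on $\Omega^\pm$.

Fix a small absolute constant $\eta>0$. Choose $r>0$ and a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,2r]$, $\chi=0$ on $[\eta,\infty)$, and $|t\chi'(t)|\le\eta$. Put
$$f_0=\tfrac32\chi(|w|)x_1y_1,\qquad f_1=\tfrac32\chi\Big(\frac{|y_1|}{\langle x_1\rangle}\Big)x_1y_1+\tfrac32\chi\Big(\frac{|y'|}{\langle x'\rangle}\Big)x'\cdot y'.$$

A *model* is a convex combination $(\rho,f)$ of $(1,0)$, $(\rho_0,f_0)$ and $(\rho_1,f_1)$. We call $(1,0)$ the *Stein model*, and $(1-s)(\rho_0,f_0)+s(\rho_1,f_1)$ *model $s$*. For small $\epsilon>0$, set
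$$\ell_i=a_i\cdot z'+\epsilon\big(b_i\rho(w)w+c_i\big),\qquad M_\rho=\{\textstyle\prod\ell_i\ne0\},$$
$$h=-\epsilon^2\sum\log|\ell_i|,\qquad\vartheta=-\epsilon^2\sum d\arg\ell_i,\qquad m=\epsilon^2\sum|\ell_i|^{-1},$$
$$\lambda=\tfrac12(x\,dy-y\,dx)+df+\vartheta,\qquad\phi=\tfrac14|z|^2+h.$$
Then $d\lambda=\omega$ is the standard symplectic form, and $\phi$ is exhausting. The Liouville field is $Z=Z_0+N$, where
$$Z_0=z/2+(\partial_yf,-\partial_xf),\qquad\iota_N\omega=\vartheta .$$
Where $\rho$ is locally constant, $N=\nabla h$. The Stein model is $M$, with $z'$ rescaled, equipped with the strictly plurisubharmonic function $\phi$.

Differentiation gives two properties of $Z_0$. In each of the factors $w$ and $z'$, with $x$ denoting the real part in that factor,
$$(\partial_yf_1,-\partial_xf_1)=(\tfrac32\chi\,x,0)+O(\eta\langle x\rangle),\tag{1}$$
and $f_0$ contributes $O(\eta)$. Also, the real and imaginary parts of the $z'$-component $Z_0'$ are combinations of $x'$ and $y'$ with bounded coefficients. Hence $|a_i\cdot Z_0'|\le C|a_i\cdot z'|$.

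Let $\Delta$ be the union, over the vertices $v$, of the sets $\{|w-v_1|\le1,\ |z'-\epsilon v'|\le\epsilon\}$. It lies over the interior of $E$.

**Lemma 4.** *Let $U=(U_1(w),U'(z'))$ be a vector field with $|U_1|\le C\langle w\rangle$ and $|a_i\cdot U'|\le C|a_i\cdot z'|$. Let $\Psi=\Psi_1(w)+\frac14|z'|^2$ with $|d\Psi_1|\le C\langle w\rangle$. For small $\epsilon$, in every model,*
$$(U+N)(\Psi+h)\ge U\Psi+\delta m^2-C\epsilon^2\langle w\rangle^2\quad\text{off }\Delta,$$
*with constants independent of $\epsilon$. On $\Delta$ the left side is at least $\delta_\epsilon m^2-C_\epsilon$.*

*Proof.* The derivative of $\rho(w)w$ is bounded, so the $w$-components of $dh$ and $N$ are $O(\epsilon m)$. The $z'$-component of $N$ is the partial gradient $\nabla'h$. Using $|a_i\cdot z'|\le|\ell_i|+C\epsilon\langle w\rangle$, we obtain
$$|Uh|+|N\Psi|\le C(\epsilon^2+\epsilon\langle w\rangle m),\qquad Nh\ge|\nabla'h|^2-C\epsilon^2m^2 .$$
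If $\rho(w)w\in E$, then $w\in E$ and $\rho(w)=1$. So for $z\notin\Delta$, the second part of Lemma 3 applies at $(\rho(w)w,z'/\epsilon)$ and gives $m\le C(|\nabla'h|+\epsilon)$. The first inequality follows by absorbing the term $\epsilon\langle w\rangle m$. On $\Delta$ we have $Nh=|\nabla h|^2$, and the first part of Lemma 3 applies. ∎

We apply Lemma 4 to finitely many bounded families of pairs $(U,\Psi)$, and take $\epsilon$ small enough for all of them. Except where smallness of $\epsilon$ is used, later constants may depend on $\epsilon$.

Put $\mu=\langle z\rangle+m$, a proper function on $M_\rho$. By (1) and Lemma 4,
$$Z\phi\ge\delta\mu^2-C.\tag{2}$$
For large $R$, the sets $\{\phi\le R\}$ therefore form a smooth family of Liouville domains. So every model is Liouville homotopic to the Stein model. Each $M_\rho$ is an open subset of its completion, and its escaping trajectories are the points of $\partial_\infty$.

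Conjugation reverses $\lambda$. Hence the real locus is a family of $Z$-invariant Lagrangians, whose components we continue to call $L_\alpha$, $\alpha\in T$. Those with $\alpha\in P$ lie in $\{x_1\le-10\}$ and are the same in every model.

### The stops

Where $\rho=0$, the manifold and its Liouville form split as a product of the $w$-plane with
$$F=\{z':\textstyle\prod(a_i\cdot z'+\epsilon c_i)\ne0\},$$
a regular fibre of $\xi$. Let $\phi_F=\phi|_{w=0}$, let $F_0$ be a large sublevel set of $\phi_F$, and let $\mathfrak c_F$ be the core of $F$.

In model $0$, the product region contains the closed right half-plane. We define $\mathcal W(M,\xi)$ using the Liouville hypersurface $\{2\}\times F_0$, pushed to infinity by $Z$. This is the usual prescription for the stop of a superpotential: deform the Stein structure to a product near a regular fibre, and stop at that fibre. The construction in [LLLM] starts from a different Stein potential, and we do not need a comparison with it.

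In every model $s$, the hypersurfaces $\{\pm2i\}\times F_0$ likewise define stops, with cores $\mathfrak f^\pm$. Let $\mathcal W^\pm$ be the category stopped at $\mathfrak f^\pm$, and $\mathcal W^0$ the category stopped at $\mathfrak f^+\cup\mathfrak f^-$. By (W2), these categories, their chamber objects and the functors between them do not depend on $s$. Rotating the fibre through a quarter turn in model $0$ gives equivalences
$$\mathcal W(M,\xi)\simeq\mathcal W^\pm\quad\text{fixing }L_\alpha\text{ for }\alpha\in P.\tag{3}$$

## 4. Generation

**Lemma 5.** *The following hold for small $\epsilon$, also when $d=1$.*

*(a) Every critical point of $\phi$ in $\Delta$ is real and lies in a chamber of $P$. Its Hessian is positive definite on real directions and negative definite on imaginary directions.*

*(b) In the Stein model, the core consists of the stable manifolds of these points and a set covered by countably many submanifolds of dimension at most $d-1$.*

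*Proof.* (a) With $t_i=\epsilon^3/\ell_i$, the critical point equation is
$$\sum t_i(b_i,a_i)=\tfrac12(\bar w,\epsilon\bar z')=(\bar w/2,O(\epsilon^2)),\qquad\operatorname{Re}w\le-9.\tag{4}$$
Since $\xi$ is a polarization, $(1,0)$ lies in no proper subspace spanned by vectors $(b_i,a_i)$. So the vectors with $|t_i|\ge\delta$ span $\mathbb R^d$, for some $\delta$ independent of $\epsilon$. Therefore
$$Q(v):=\epsilon^2\sum\frac{(\epsilon b_iv_1+a_i\cdot v')^2}{|\ell_i|^2}\ge\delta\epsilon^{-2}|v|^2\qquad(v\in\mathbb R^d).$$
Now $0=y\cdot\nabla_y\phi=\frac12|y|^2-Q(y)$ forces $y=0$. At a real point the Hessian is $\frac12+Q$ on real directions and $\frac12-Q$ on imaginary directions.

Let $v$ span an extreme ray of the recession cone of the chamber, in the original coordinates. Then $t_i(b_i,a_i)\cdot v\ge0$ for all $i$, so (4) gives $v_1\le C\epsilon^2|v|$. There are finitely many such rays, and none has $v_1=0$. Hence $v_1<0$, and the chamber lies in $P$.

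(b) At a critical point off $\Delta$, Lemma 4 gives $m\le C\epsilon$, so the numbers $\epsilon/\ell_i$ are bounded. The Hessian is therefore
$$\tfrac12|dz|^2+\operatorname{Re}\sum(\epsilon/\ell_i)^2(a_i\cdot dz')^2+O(\epsilon).$$
The middle term is nonnegative on a real subspace of $\mathbb C^{d-1}$ of dimension $d-1$. Adding the $w$-plane gives a positive definite subspace of dimension $d+1$. So the local centre-stable manifolds have dimension at most $d-1$. Bounded gradient trajectories converge because $\phi$ is real analytic, and (b) follows. ∎

We now specify $z'$. Apply the construction of §3 to the arrangement induced on $\{x_1=0\}$, with any polarization. Choose $z'$ so that $\phi_F$ is the potential of the resulting Stein model, up to dilation, scaling and an additive constant. This choice is made before choosing $\epsilon$. In model $0$, Lemma 5 then describes $\mathfrak c_F$, with $d-1$ in place of $d$.

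**Proposition 6.** *The chambers in $P$ generate $\mathcal W^+$ and $\mathcal W^-$. The chambers in $T$ generate $\mathcal W^0$.*

*Proof.* Work in model $0$. On $\{x_1\ge-\frac12\}$ the flow is a product, and $\dot x_1$ is $x_1$ times a function that is at least $\frac14$. For $|w|\le2r$ the base field is $(2x_1,-y_1)$. On $\{x_1\le-\frac12\}$, Lemma 4 gives $Z\phi>0$ off $\Delta$, while $Z=\nabla\phi$ on $\Delta$. Thus each of the three relative cores is contained in
$$(i\mathbb R\times\mathfrak c_F)\ \cup\bigcup_{o\in\Delta,\ Z(o)=0}W^s(o).$$

On the real locus, $Z\phi>0$ except at zeros of $Z$. Each zero is a source within the real locus, by Lemma 5(a) and strict convexity of $\phi_F$ on real chambers. By connectedness, each chamber contains exactly one zero and flows out of it. In particular, the unstable manifolds of the zeros in $\Delta$ are chambers of $P$.

Any compactly supported flow on $i\mathbb R$, acting on $i\mathbb R\times\mathfrak c_F$, extends to a compactly supported Hamiltonian flow: cut off a Hamiltonian of the form $x_1g(y_1)$.

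For $\mathcal W^-$, the part of the relative core in $\{x_1=0\}$ lies in $i(-\infty,1]\times\mathfrak c_F$. Any object meets this set compactly. Push the intersection upwards until it is empty, and apply Lemma 1. The case of $\mathcal W^+$ is symmetric.

An object of $\mathcal W^0$ meets $i\mathbb R\times\mathfrak c_F$ compactly. Push the intersection into $\{|y_1|<r\}$. By Lemma 5(b) for $F$ and general position, we may assume it lies in the sets $i(-r,r)\times W^s_F(o')$, with $o'$ as in Lemma 5(a). Such a set lies in the stable manifold of the hyperbolic zero $(0,o')$, whose unstable manifold is a chamber. Lemma 1 applies again. ∎

## 5. Reeb dynamics

Write $X_g=(-\partial_yg,\partial_xg)$. On a level set of $g$ with $Zg>0$, the Reeb field is $X_g/Zg$. If $\theta=\iota_V\omega$, then $\theta(X_g)=Vg$. So Lemma 4 estimates closed one-forms along the Reeb flow.

### A contact form on the complement of $\mathfrak f^-$

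Work in model $s$. Put
$$q=\langle w\rangle+y_1,\qquad\psi=\tfrac14q^2+\tfrac14|z'|^2+h,\qquad G=-q(x_1+q),\qquad\theta^-=dG+\vartheta.$$
Note that $\Omega^-=\{q\le\frac14\langle w\rangle\}$. On the real axis $G\le0$, and on the negative real axis $G\ge-1$.

**Lemma 7.** *For large $R$, the hypersurface $Y_R^-=\{\psi=R\}$ defines a contact form on $\partial_\infty\setminus\mathfrak f^-$ with complete Reeb flow. Chords between real points avoid $\operatorname{int}\Omega^-$. On $Y_R^-$ away from $\operatorname{int}\Omega^-$,*
$$Z\psi\ge\delta\mu^2,\qquad\theta^-(X_\psi)\ge\delta(\langle w\rangle^2+m^2),$$
*with $\delta$ independent of $R$.*

*Proof.* Away from $\operatorname{int}\Omega^-$, the function $\psi$ is proper, and (1) gives
$$Z_0q\ge\tfrac12(q-\langle w\rangle^{-1})-O(\eta\langle w\rangle)\ge\tfrac1{10}\langle w\rangle-1.$$
Lemma 4 then gives $Z\psi\ge\delta\mu^2-C$ there. Over $\Omega^-$,
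$$Z\psi=\tfrac14(q^2-q/\langle w\rangle)+Z_F\phi_F.$$
By (2), it follows that $Z\psi\ge1$ wherever $\psi$ is large.

An escaping trajectory with $\psi$ bounded eventually lies over $\Omega^-$, with $q$ and $\phi_F$ bounded. These are exactly the trajectories ending in $\mathfrak f^-$. Every other escaping trajectory crosses $Y_R^-$ once. The Reeb field is bounded and $Y_R^-$ is closed in $\mathbb C^d$, so the flow is complete.

In the product region, $X_\psi$ preserves $q$ and satisfies
$$\dot x_1=-q^2/2\langle w\rangle<0.\tag{5}$$
Since $\langle w\rangle=(q^2+1+x_1^2)/2q$, we have $\Omega^-=\{x_1^2\ge7q^2-1\}$. So a Reeb trajectory that enters $\operatorname{int}\Omega^-$ never leaves it.

Finally, away from $\operatorname{int}\Omega^-$,
$$dG(X_{q^2/4})=q^3/2\langle w\rangle\ge\langle w\rangle^2/128.$$
Apply Lemma 4 with $\iota_U\omega=dG$. Off $\Delta$ use that $\epsilon$ is small. On $\Delta$ use that $m$ is large when $R$ is large. ∎

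### An auxiliary stop

Now work in model $1$. On $\{|y|\le2r\}$ the $\ell_i$ are complexified real affine functions, and
$$\lambda=2x\,dy+y\,dx+\vartheta,\qquad Z=\nabla\big(|x|^2-\tfrac12|y|^2+h\big),$$
$$y\cdot\nabla_yh=-\epsilon^2\sum(\operatorname{Im}\ell_i)^2/|\ell_i|^2\le0.\tag{6}$$
Hence $Z|y|^2\le-2|y|^2$ there. The zeros of $Z$ in this region are real. By strict convexity there is exactly one, $o_\alpha$, in each chamber $\alpha\in T$. It is hyperbolic, with unstable manifold $L_\alpha$.

For large $R$, let $Y_R^\circ$ be the boundary of $\{\psi\le R\}\cup\{|y|\ge r\}$, with its compact corner rounded. The field $Z$ points outwards along it. The trajectories crossing it are the escaping trajectories that meet $\{|y|\le r\}$. They form an open subset of $\partial_\infty$ that is independent of $R$. Let $\mathfrak g$ be its complement. Then $\mathfrak g\supset\mathfrak f^+\cup\mathfrak f^-$, and all chambers avoid $\mathfrak g$.

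**Lemma 8.** *For large $R$, the Reeb flow on $Y_R^\circ$ is complete, and $\theta^\circ=d(x\cdot y)+\vartheta$ is positive on the Reeb field. Where $|y|\le r/2$, we have $\theta^\circ(X_\psi)\ge\delta\mu^2$ on $Y_R^\circ$, with $\delta$ independent of $R$.*

*Proof.* Outside a compact set, $Y_R^\circ$ lies in $\{|y|=r\}$, whose characteristics are the lines $t\mapsto x+ty+iy$. Along such a line, each $\ell_i$ is either constant or has constant nonzero imaginary part. So the line never reaches a hyperplane. By (6), $\lambda$ is at least $r^2$ on its velocity. This proves completeness.

The field dual to $\theta^\circ$ is $V=(x,-y)+N$. By (6), $V|y|^2<0$ near $\{|y|=r\}$. By Lemma 4, $V\psi\ge\delta\mu^2-C$ on $\{|y|\le2r\}$. So $V$ points outwards along $Y_R^\circ$, including along the rounded corner. ∎

**Proposition 9.** *(a) The chambers in the category stopped at $\mathfrak g$ satisfy condition (1) of Lemma 2.*

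*(b) For $\alpha\in P$ and $\gamma\in T$, all four maps below are isomorphisms:*
$$HW_{\mathfrak g}(L_\alpha,L_\gamma)\to HW_{\mathfrak f^+\cup\mathfrak f^-}(L_\alpha,L_\gamma)\to HW_{\mathfrak f^-}(L_\alpha,L_\gamma),$$
$$HW_{\mathfrak g}(L_\gamma,L_\alpha)\to HW_{\mathfrak f^+\cup\mathfrak f^-}(L_\gamma,L_\alpha)\to HW_{\mathfrak f^+}(L_\gamma,L_\alpha).$$

*Proof.* (a) A chord on $Y_R^\circ$ of total weight $k$ between real points has $\int\theta^\circ=\pi\epsilon^2k$. So $k>0$. By (W1) and (W3), total weights $\le0$ are computed by a small pushoff, which gives $\bigoplus H^*(L_\alpha)=\Bbbk$.

Let $O$ be the $r/2$-neighbourhood of $L_\alpha$. Since $|Z|,|d\psi|\le C\mu$, on $Y_R^\circ\cap O$ we have
$$\theta^\circ(\mathrm{Reeb})\ge\delta,\qquad|\mathrm{Reeb}|\le C/\mu,$$
with constants independent of $R$. Moreover $\mu\to\infty$ uniformly there as $R\to\infty$.

Given $k\ge0$, choose $t_0>(\pi\epsilon^2k+1)/\delta$. Then choose $R$ so large that the Reeb flow of $L_\alpha\cap Y_R^\circ$ stays in $O$ until time $t_0+1$. No chord starting on $L_\alpha$ has both total weight $\le k$ and length $\ge t_0$. For generic $t\in[t_0,t_0+1]$, the map
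$$HF(L_\alpha^t,L_\gamma)\to HW_{\mathfrak g}(L_\alpha,L_\gamma)\tag{7}$$
is therefore an isomorphism in total weights $\le k$. This proves finite generation.

(b) Let $\alpha\in P$. Then $|z'|\le C\langle w\rangle$ on $O$, and $Y_R^-$ coincides with $Y_R^\circ$ in $O$. By Lemma 7, after decreasing $\delta$, we also have $\theta^-(\mathrm{Reeb})\ge\delta$ there.

Along any chord from $L_\alpha$ to $L_\gamma$ on $Y_R^-$, the form $\theta^-$ is positive. If the chord has total weight $\le k$, the bounds on $G$ give $\int\theta^-\le\pi\epsilon^2k+1$. So its length is again less than $t_0$. The source of (7) thus also computes $HW_{\mathfrak f^-}(L_\alpha,L_\gamma)$ in total weights $\le k$. Since $k$ is arbitrary, the composite in the first row is an isomorphism.

For the second map of that row we may use model $0$. By (5), the Reeb flow on $Y_R^-$ keeps $\partial_\infty L_\alpha$ in $\{x_1<0\}$, so it avoids $\mathfrak f^+$. By (W1) it is cofinal for both stops, and the map is an isomorphism. This proves the first row. The second follows by complex conjugation, which reverses Reeb flows, preserves $\mathfrak g$ and exchanges $\mathfrak f^\pm$. ∎

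## 6. The dual planes

**Theorem 10.** *In model $1$ stopped at $\mathfrak g$, the full subcategory on all chambers is quasi-isomorphic to $\mathcal B$.*

*Proof.* By Proposition 9(a), it suffices to construct objects $S_\alpha$ satisfying conditions (2) and (3) of Lemma 2.

**Step 1: Legendrian spheres.** Let $u\in\mathbb R^d$ be a unit vector and $0<\sigma\le2r$. At the point $o_\alpha+(p+i\sigma)u$, each ratio $\ell_i/\ell_i(o_\alpha)$ is either nonreal or equal to $1$. So the point avoids the hyperplanes. Let $\operatorname{Arg}_{\alpha,i}$ be the principal argument of this ratio.

On the cylinder $\{o_\alpha+(p+ir)u\}$ we have $\lambda=dk_\alpha$, where
$$k_\alpha=rp+2r\,o_\alpha\cdot u-\epsilon^2\sum_i\operatorname{Arg}_{\alpha,i}=rp+O(1),\qquad\partial_pk_\alpha\ge r.$$
Thus $\Lambda_\alpha^\tau=\{k_\alpha=r\tau\}$ is a Legendrian sphere on which $p=\tau+O(1)$. For large $\tau$ it lies in $Y_R^\circ$, and the time-$t$ Reeb flow carries it to $\Lambda_\alpha^{\tau+t/r}$.

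**Step 2: graphs.** Choose smooth profiles $\sigma_0>\sigma_1>\sigma_2>0$ on $(0,\infty)$ with the following shape.

- $\sigma_j$ starts at $0$ and is linear until it reaches $r$.
- It increases with positive derivative until it reaches a height $r_j>r$. This happens before $p=\min_{\alpha\ne\beta}|o_\alpha-o_\beta|$.
- It is then constant until $p=\tau_j-1$.
- It decreases on $[\tau_j-1,\tau_j+1]$, crosses $r$ transversely at $\tau_j$, and is afterwards a positive constant $r_j'<r$.

Choose the initial slopes first, then $R$, then $\tau_0\gg\tau_1\gg\tau_2\gg0$, and finally the $r_j$ close to $r$. Put
$$\Gamma_\alpha^j=\{o_\alpha+(p+i\sigma_j(p))u:\ p\ge0,\ |u|=1\}.$$
This is the graph $y=\nabla g_{\alpha,j}(x)$, where $g_{\alpha,j}(x)=\int_0^{|x-o_\alpha|}\sigma_j$. Grade it by scaling it to $\mathbb R^d$, and give it the branch $\operatorname{Arg}_\alpha$.

For $j<k$, the graphs $\Gamma_\alpha^j$ and $\Gamma_\beta^k$ meet exactly once. If $\alpha=\beta$, they meet at $o_\alpha$. Otherwise an intersection satisfies
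$$o_\alpha-o_\beta=(p'-p)u,\qquad\sigma_j(p)=\sigma_k(p').$$
The only solution has $p$ on the rising part of $\sigma_j$, at height $r_k$, and $p'=p+|o_\alpha-o_\beta|$ on the plateau of $\sigma_k$. The Hessian of $g_{\alpha,j}-g_{\beta,k}$ there has eigenvalues $\sigma_j'(p)$ and $r_k/p-r_k/p'$. In both cases the intersection is a nondegenerate minimum of the difference.

At the intersection, $\operatorname{Im}\ell_i$ has the sign of $\ell_i(o_\alpha)-\ell_i(o_\beta)$. So $\operatorname{Arg}_{\beta,i}-\operatorname{Arg}_{\alpha,i}$ is $-\pi$ if $H_i$ separates the chambers, and $0$ otherwise. The weight is therefore $-\operatorname{sep}(\alpha,\beta)$.

**Step 3: conical ends.** Near its descending crossing of $\{|y|=r\}$, the Lagrangian $\Gamma_\alpha^j$ is a graph $x=\nabla K_0(y)$. The Liouville flow-out of $\Lambda_\alpha^{\tau_j}$ is locally a graph $x=\nabla K_1(y)$. Both functions can be normalized to equal $o_\alpha\cdot y$ on $\{|y|=r\}$. Their normal derivatives there differ by $O(1)$, uniformly in $\tau_j$.

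Interpolate from $K_0$ to $K_1$ with a cutoff in $|y|$ of small width $\kappa$. This changes $x$ by $O(1)u+O(\kappa)$. For small $\kappa$, the modified Lagrangian $\widetilde\Gamma_\alpha^j$ avoids the hyperplanes. It is $Z$-invariant near $\Lambda_\alpha^{\tau_j}$. No new intersections appear for $j\ne k$, because the $\tau_j$ are far apart.

Let $D$ be the region bounded by $Y_R^\circ$, intersected with a very large sublevel set of $\phi$, with corners rounded. It is a Liouville domain with the same completion. By our order of choices, $\widetilde\Gamma_\alpha^j\cap D$ is a disc with boundary $\Lambda_\alpha^{\tau_j}$. Let $S_\alpha^j$ be its completion. Varying the profile shows that $S_\alpha^0,S_\alpha^1,S_\alpha^2$ are isotopic away from $\mathfrak g$. They represent one object $S_\alpha$.

**Step 4: generation and Floer groups.** Since $r_j$ is close to $r$ and $Z$ is transverse to $\{|y|=r\}$, every point of $S_\alpha^j$ lies on a trajectory meeting $\{|y|\le r\}$. Such a trajectory either escapes away from $\mathfrak g$ or converges to some $o_\beta$. By Lemma 1, the chambers generate $S_\alpha$.

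By Step 1, wrapping $\Lambda_\alpha^{\tau_j}$ never meets the real locus, and never meets $\Lambda_\beta^{\tau_k}$ for $k>j$. So the corresponding wrapped groups are ordinary Floer groups:
$$HW_{\mathfrak g}(S_\alpha,L_\beta)=\delta_{\alpha\beta}\mathbb Z,\qquad HW_{\mathfrak g}(S_\alpha^j,S_\beta^k)=\mathbb Z .$$
The first has weight zero, and the second has weight $-\operatorname{sep}(\alpha,\beta)$. Every generator is a nondegenerate minimum of a difference of generating functions, so all have the same degree. That degree is zero, because the generator of $HW_{\mathfrak g}(S_\alpha,S_\alpha)$ is, up to sign, the unit.

**Step 5: products.** Regard $\mathbb C^d=T^*\mathbb R^d$ as a subset of $T^*\mathbb S^d$. Far beyond $D$ we have $g_{\alpha,j}=r_j'|x-o_\alpha|+\text{const}$. Interpolate this slowly to $r_j'|x|+\text{const}$, and then to $r_j'b(|x|)+\text{const}$, where $b$ increases to a nondegenerate maximum at $\infty\in\mathbb S^d$.

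This closes each $\widetilde\Gamma_\alpha^j$ to a sphere that is Hamiltonian isotopic to the zero section. For $j<k$, each pair acquires just one further intersection point. Its Floer cohomology is $H^*(\mathbb S^d)$, and the point from Step 2 generates $HF^0$. Choosing isomorphisms of all these spheres with the zero section gives generators $\mathsf y^{jk}_{\alpha\beta}$ such that
$$\mathsf y^{01}_{\alpha\beta}\,\mathsf y^{12}_{\beta\gamma}=\mathsf y^{02}_{\alpha\gamma}\tag{8}$$
in $T^*\mathbb S^d$, for all $\alpha,\beta,\gamma$.

Suppose $\beta$ is between $\alpha$ and $\gamma$. Use almost complex structures of contact type for $\lambda$ near $\partial D$. We show that every triangle $v$ contributing to (8) lies in $D$, following [AS, Lemma 7.2].

The area of $v$ is the action difference $a$ of its corners, computed with the canonical primitive on $T^*\mathbb S^d$. Let $a_\lambda$ be the action difference computed with $\lambda$ on the three discs in $D$. On $D$ the two primitives differ by $\vartheta$ plus an exact form. Hence, by Step 2,
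$$a_\lambda-a=\pm\pi\epsilon^2\sum_i\big(\operatorname{sep}(\alpha,\beta)+\operatorname{sep}(\beta,\gamma)-\operatorname{sep}(\alpha,\gamma)\big)_i=0.$$
Move $\partial D$ slightly along $Z$ to make it transverse to $v$. The primitive of $\lambda$ on each disc is constant on its boundary sphere, which is connected since $d\ge2$. Stokes' theorem and the contact type condition give
$$\int_{v^{-1}(D)}v^*\omega=a_\lambda+\int_{v^{-1}(\partial D)}v^*\lambda\ \ge\ a_\lambda=a .$$
So $v$ has no area outside $D$, and lies in $D$.

The same inequality confines triangles in the completion of $D$. The two moduli spaces therefore coincide. Their orientations agree because the discs have unique spin structures. Thus (8) holds in our wrapped category whenever $\beta$ is between $\alpha$ and $\gamma$.

Identify the three copies of $S_\alpha$ by the isomorphisms $\mathsf y^{jk}_{\alpha\alpha}$, which are compatible by (8). The cases $\beta=\alpha$ and $\beta=\gamma$ of (8) show that the three elements $\mathsf y^{jk}_{\alpha\beta}$ become a single element $\mathsf y_{\alpha\beta}$. Now (8) is condition (3) of Lemma 2. ∎

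## 7. Proofs of Theorems A and B

**Proof of Theorem A.** By Theorem 10 and Proposition 9(b), the full subcategory of $\mathcal W^-$ on $P$ is quasi-isomorphic to $\mathcal B_P$. It generates by Proposition 6. Apply the equivalence (3). ∎

**Proof of Theorem B.** Theorem 10 and shrinking of stops give functors
$$\operatorname{Perf}\mathcal B\xrightarrow{\ I\ }\operatorname{Perf}\mathcal W^0\xrightarrow{\ Q^\pm\ }\operatorname{Perf}\mathcal W^\pm .$$
Propositions 6 and 9 give the following.

- The image of $I$ split-generates.
- $I$ and $Q^-$ are bijective on morphisms out of $\mathcal P$.
- $I$ and $Q^+$ are bijective on morphisms into $\mathcal P$.
- Both functors $Q^\pm I$ restrict to equivalences on $\mathcal P$.

In particular $\ker Q^-I=\mathcal P^\perp$. For $X\in\operatorname{Perf}\mathcal B$, choose $X'\in\mathcal P$ and an isomorphism $Q^-IX'\to Q^-IX$. It lifts to a morphism $X'\to X$ with cone in $\mathcal P^\perp$. Hence $Q^-I$ induces an equivalence
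$$\operatorname{Perf}\mathcal B/\mathcal P^\perp\simeq\operatorname{Perf}\mathcal W^- .$$

Dually, $\mathcal P$ and ${}^\perp\mathcal P$ generate $\operatorname{Perf}\mathcal B$. Their images under $I$ are semiorthogonal and split-generate $\operatorname{Perf}\mathcal W^0$. It follows that $\ker Q^+={}^\perp(I\mathcal P)$ is split-generated by $I({}^\perp\mathcal P)$.

In model $0$ the fibre $F_0$ is Stein, hence Weinstein after perturbation, so stop removal (W2) applies. It says that $\ker Q^+$ is split-generated by the linking discs of $\mathfrak f^-$, and that $\mathcal W(M)$ is the quotient of $\mathcal W^-$ by those discs. This proves the formula.

It remains to choose $P$ using only the affine oriented matroid, which already determines $\mathcal B$. Take $d$ hyperplanes meeting in a vertex, with linear parts $e_1,\dots,e_d$. For small $t>0$, the function $\xi=\sum t^je_j$ is a polarization. A chamber lies in $P$ exactly when, on each extreme ray of its recession cone, the first nonzero $e_j$ is negative. These signs are part of the affine oriented matroid. ∎

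## 8. Proof of Proposition C

Suppose $\mathcal A$ is simple. For $\alpha\in T$, let $\mathcal K_\alpha$ be the simplicial complex of sets $I$ such that $\overline L_\alpha\cap\bigcap_{i\in I}H_i\ne\emptyset$. By simplicity, flipping the signs of $\alpha$ in any $I\in\mathcal K_\alpha$ gives another chamber.

Let $\widetilde B_T$ have a basis $b_{\alpha,\nu}$, for $\alpha\in T$ and $\nu\in\mathbb N^n$ with $\operatorname{supp}\nu\in\mathcal K_\alpha$. This element has weight $\nu$ and degree $\sum\nu_i$. It goes from $\alpha$ to the chamber obtained by flipping the signs at which $\nu_i$ is odd. A composable product adds weights, and is zero if the resulting support is not allowed.

The part of $\widetilde B_T$ with endpoints in $P$ is $\widetilde B(\mathcal A,\xi)$. Indeed, the monomial $u^kf_{\alpha\beta}$ of [LLM] is $b_{\alpha,\,2k+\operatorname{sep}(\alpha,\beta)}$.

Define $\Phi:\mathcal B\to\widetilde B_T$ on generators. If only $H_i$ separates $\alpha$ from $\beta$, put
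$$\Phi(\mathsf x_{\alpha\beta})=(-1)^{\#\{j<i\,:\,\alpha_j=-\}}\,b_{\alpha,\operatorname{sep}(\alpha,\beta)}.$$
Send the other generators to zero. To see that $\Phi$ is a chain map, it suffices to consider chambers separated by exactly two hyperplanes $H_i,H_j$. If $\{i,j\}\in\mathcal K_\alpha$, the two terms cancel. Otherwise each term vanishes.

By the fundamental theorem on twisting morphisms [LV, Theorem 2.3.1], $\Phi$ is a quasi-isomorphism if the twisted tensor product of $\widetilde B_T$ with the coalgebra $\bigoplus\mathbb Z[\beta\gamma]$ is acyclic in every nonzero weight. This criterion holds over $\mathbb Z$: each weight space is finite and free, so we may test over every prime field.

Fix the initial chamber $\alpha$ and a weight $\nu\ne0$. These determine the final sign vector $\gamma$, and the complex is zero unless $\gamma\in T$. Put $I_2=\{i:\nu_i\ge2\}$. Index the basis element $b\otimes[\beta\gamma]$ by
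$$I=\operatorname{supp}\nu\setminus\operatorname{supp}\operatorname{sep}(\beta,\gamma).$$
Up to signs of basis elements, the complex becomes the augmented cochain complex of
$$\{I\subset\operatorname{supp}\nu:\ I\cup I_2\in\mathcal K_\alpha\}.$$

If $I_2\ne\emptyset$, this simplicial complex is void or a cone. If $I_2=\emptyset$, it is the nerve of the faces $\overline L_\alpha\cap H_i$, for the $H_i$ separating $\alpha$ from $\gamma$. Their union is the part of $\partial\overline L_\alpha$ visible from a point of $L_\gamma$. Sliding towards that point deformation retracts $\overline L_\alpha$ onto this union, so the nerve is contractible. Thus $\Phi$ is a quasi-isomorphism, and $\mathcal B_P\simeq\widetilde B(\mathcal A,\xi)$.

For non-formality, take three concurrent lines, together with three more lines forming a triangle around their common point. The six chambers $0,\dots,5$ around that point are bounded, so they lie in $P$. The arrows between adjacent chambers are closed, and
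$$d\mathsf x_{02}=-\mathsf x_{01}\mathsf x_{12},\qquad d\mathsf x_{13}=-\mathsf x_{12}\mathsf x_{23}.$$
The Massey product $\langle\mathsf x_{01},\mathsf x_{12},\mathsf x_{23}\rangle$ is represented by $\pm(\mathsf x_{01}\mathsf x_{13}+\mathsf x_{02}\mathsf x_{23})$. It has no indeterminacy, since $H^1\mathcal B(0,2)=H^1\mathcal B(1,3)=0$. The only degree-two boundaries from $0$ to $3$ are multiples of
$$d\mathsf x_{03}=-\mathsf x_{01}\mathsf x_{13}-\mathsf x_{02}\mathsf x_{23}-\mathsf x_{04}\mathsf x_{43}-\mathsf x_{05}\mathsf x_{53}.$$
So the Massey product is nonzero, and $\mathcal B_P$ is not formal. ∎

## References

- [AI] Y. Asao, S. O. Ivanov, *Magnitude homology is a derived functor*, arXiv preprint (2024).
- [AS] M. Abouzaid, P. Seidel, *An open string analogue of Viterbo functoriality*, Geom. Topol. 14 (2010).
- [Au] D. Auroux, *Fukaya categories of symmetric products and bordered Heegaard–Floer homology*, J. Gökova Geom. Topol. 4 (2010).
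- [BLPPW] T. Braden, A. Licata, C. Phan, N. Proudfoot, B. Webster, *Localization algebras and deformations of Koszul algebras*, Selecta Math. 17 (2011).
- [BLPW] T. Braden, A. Licata, N. Proudfoot, B. Webster, *Gale duality and Koszul duality*, Adv. Math. 225 (2010).
- [EL] T. Ekholm, Y. Lekili, *Duality between Lagrangian and Legendrian invariants*, Geom. Topol. 27 (2023).
- [GPS1] S. Ganatra, J. Pardon, V. Shende, *Covariantly functorial wrapped Floer theory on Liouville sectors*, Publ. Math. IHÉS 131 (2020).
- [GPS2] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).
- [H] R. Hepworth, *Magnitude cohomology*, Math. Z. 301 (2022).
- [K] J. Koizumi, *Magnitude homology of tope graphs*, arXiv:2607.11863.
- [LLLM] S. Lee, Y. Li, S.-Y. Liu, C. Y. Mak, *Fukaya categories of hyperplane arrangements*, Geom. Topol. 29 (2025), 4841–4909.
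- [LLM] A. Lauda, A. Licata, A. Manion, *From hypertoric geometry to bordered Floer homology via the $m=1$ amplituhedron*, arXiv:2009.03981.
- [LP] Y. Lekili, A. Polishchuk, *Homological mirror symmetry for higher-dimensional pairs of pants*, Compos. Math. 156 (2020).
- [LV] J.-L. Loday, B. Vallette, *Algebraic Operads*, Springer, 2012.
- [V] A. Varchenko, *Critical points of the product of powers of linear functions and families of bases of singular vectors*, Compositio Math. 97 (1995).
- [Y] M. Yoshinaga, *Hyperplane arrangements and Lefschetz's hyperplane section theorem*, Kodai Math. J. 30 (2007).
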